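\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\XX}{\mathfrak X}
\newcommand{\m}{\mathsf m}
\newcommand{\dd}{\mathsf d}
\newcommand{\rr}{\mathsf r}
\newcommand{\Ch}{\mathsf{Ch}}
\newcommand{\Cyl}{\mathrm{Cyl}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\df}{\,\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\renewcommand{\paragraph}[1]{\medskip\noindent\emph{#1}.\quad}

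\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Nash-type Embedding Theorems and Cheeger Energies\\ for Strongly Local Dirichlet Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every quasi-regular strongly local Dirichlet form is, after a time change, the Cheeger energy of a measure on Hilbert space. The Hilbert space can be taken finite-dimensional exactly when the martingale dimension $p$ is finite, and then dimension $p+10$ suffices. For recurrent forms the measure has compact support, and arc length in the support has the Rademacher and Sobolev-to-Lipschitz properties.

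As an application, the time-changed diffusion obeys the integral Varadhan formula for arc length. This includes Brownian motion on Sierpi\'nski carpets.
\end{abstract}

\tableofcontents

\section{Introduction and Main Results}

\subsection{Introduction}
On a complete Riemannian manifold, distance and heat flow determine each other. One direction is Varadhan's formula~\cite{Var67},
\begin{equation}\label{eq:Var}
\lim_{t\to0}\big(-4t\log \mathsf p_t(x,y)\big)=\dd(x,y)^2 .
\end{equation}
In the other direction, the Dirichlet integral is obtained by relaxing the integral of the squared local Lipschitz constant. This relaxation makes sense on any metric measure space, where it defines the \emph{Cheeger energy}~\cite{Che99,AGS14}. Analysis on a non-smooth space can thus start either from a strongly local Dirichlet form or from a distance and a measure. We ask how much more general the first starting point is.

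The known general results are conditional. Hino and Ram\'irez~\cite{HR03} proved an integral form of~\eqref{eq:Var} in which the right-hand side is defined by the Dirichlet form itself. Dello Schiavo and Suzuki~\cite{DS21} identified it with a given distance, provided that this distance has the \emph{Rademacher} and \emph{Sobolev-to-Lipschitz} properties. Ambrosio, Gigli and Savar\'e~\cite{AGS15} showed, under topological assumptions, that a form is the Cheeger energy of its intrinsic distance precisely when it is \emph{upper regular}; see also Koskela--Zhou~\cite{KZ12}.

A given form can fail to be geometric in several ways. On fractals the energy measures are typically singular~\cite{Kus89}, and the intrinsic distance vanishes. On Wiener and configuration spaces the intrinsic distance is almost everywhere infinite. Even on $\R^2$, Sturm~\cite{Stu97} found uniformly elliptic forms which differ from the Dirichlet integral and whose intrinsic distance is the Euclidean one.

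On the Sierpi\'nski gasket a time change repairs the defect. Harmonic coordinates embed the gasket in the plane. With the Kusuoka measure as speed measure, the form becomes the Cheeger energy of Euclidean arc length, and~\eqref{eq:Var} holds; see Kigami~\cite{Kig08}, Kajino~\cite{Kaj12} and~\cite{KZ12}. Hino~\cite{Hin14} compared arc length with the intrinsic distance on further fractals. For general forms one has coordinates with measurable coefficients (Hino~\cite{Hin13a}, Hinz--Teplyaev~\cite{HT15}), but these do not recover the form from a distance.

\medskip

Here we show that a time change always suffices. Up to time change, every symmetric diffusion without killing inside is the canonical diffusion of a measure on Hilbert space. Moreover, its martingale dimension equals, up to a bounded additive error, the least dimension of a Hilbert space in which it can be so realized.

\subsection{Main Results}
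For a function $F$ on a metric space $Y$ put $\lip F(y):=\lim_{r\downarrow0}\Lip(F|_{B_r(y)})$. If $Y$ is complete and separable, and $\nu$ is finite on bounded sets, the Cheeger energy is
\[
\Ch_{Y,\nu}(f):=\inf\Big\{\liminf_k\int(\lip F_k)^2\df\nu\ :\ F_k\to f\text{ in }L^2(\nu)\Big\},
\]
where the $F_k$ are Lipschitz with bounded support. Using slopes instead of $\lip$ gives the same functional~\cite{AGS13}. Subsets of a Hilbert space carry the norm distance unless stated otherwise.

Let $(\E,\F)$ be a quasi-regular strongly local Dirichlet form on $L^2(X,\m)$. Its \emph{index} $p\in\{0,1,\dots,\infty\}$ is the least number such that, for all $f_1,\dots,f_k\in\F$, the matrix of densities of the mutual energy measures of the $f_i$ has rank at most $p$ almost everywhere. Densities are taken with respect to any dominating measure. The index equals the martingale dimension of the diffusion~\cite{Hin10}. Throughout,
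\[
\HH=\ell^2,\qquad\text{or}\qquad \HH=\R^{p+10}\quad\text{if }p<\infty .
\]
We first work under the normalization
\begin{equation}\label{eq:N}\tag{N}
\m X<\infty,\qquad 1\in\F,\qquad \E(f)=\int\Gamma(f)\df\m\ \text{ for a carr\'e du champ }\Gamma .
\end{equation}
Every recurrent form has a time change satisfying~\eqref{eq:N}; see \S\ref{s:General}.

\paragraph{On Cheeger energies}
Our first result is an isometric embedding theorem.

\begin{theorem}\label{t:Embed}
Assume~\eqref{eq:N} and let $\eps>0$. There are a density $\rho\ge1$ with $\|\rho-1\|_{L^1(\m)}<\eps$ and a quasi-continuous map $\Phi\colon X\to\HH$ such that $\nu:=\Phi_\sharp(\rho\m)$ has compact support $K$, and:
\begin{enumerate}[$(i)$]
\item $\Phi$ is a quasi-homeomorphism from the time-changed form $(\E,\F\cap L^2(\rho\m))$ on $L^2(\rho\m)$ onto $\Ch_{K,\nu}$;
\item there is a measurable field $P$ of orthogonal projections of $\HH$ such that $\Ch_{K,\nu}(F)=\int|P\nabla F|^2\df\nu$ for all smooth cylinder functions $F$;
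\item if $X$ is compact, the form is regular and $\HH=\ell^2$, then $\Phi$ is a homeomorphism onto $K$.
\end{enumerate}
\end{theorem}

The factor $\rho$ cannot be omitted, by Sturm's example (Remark~\ref{r:Sturm}). Without any normalization we obtain the following.

\begin{theorem}\label{t:General}
Every quasi-regular strongly local Dirichlet form has a time change that is quasi-homeomorphic to $\Ch_{Y,\nu}$, where $Y\subset\ell^2$ is a proper metric space and $\nu$ is a Radon measure on $Y$. If the form is regular, the quasi-homeomorphism can be taken to be a homeomorphism of $X$ onto $Y$.

Up to quasi-homeomorphism, $Y$ can be taken in some $\R^N$ if and only if the index $p$ is finite. The least such $N$ satisfies $p\le N\le p+10$.
\end{theorem}

Conversely, the Cheeger energy of a measure on Hilbert space is always quadratic~\cite{DGPS21}, and hence a strongly local Dirichlet form. So Theorem~\ref{t:General} characterizes these forms up to time change.

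\paragraph{On the Sobolev-to-Lipschitz property and Varadhan asymptotics}
For a compact set $K\subset\HH$, let $\dd_K(y,y')\in[0,\infty]$ be the infimum of the lengths of curves in $K$ joining $y$ to $y'$.

\begin{theorem}\label{t:Varadhan}
In Theorem~\ref{t:Embed}, $\Phi$ and $\rho$ can be chosen so that also the following hold.
\begin{enumerate}[$(i)$]
\item A bounded $\nu$-measurable function on $K$ lies in the domain of $\Ch_{K,\nu}$, with carr\'e du champ at most $1$, if and only if it has a $\nu$-version which is $1$-Lipschitz for $\dd_K$.
\item Let $T_t$ be the semigroup of $\Ch_{K,\nu}$, and let $A,B\subset K$ be Borel sets of positive measure. Then
\[
\lim_{t\to0}\Big(-4t\log\int_AT_t1_B\df\nu\Big)=\max_{A',B'}\dd_K(A',B')^2 ,
\]
where $A'\subset A$ and $B'\subset B$ range over the Borel subsets of full measure.
\end{enumerate}
\end{theorem}

Assertion $(i)$ is the conjunction of the two properties assumed in~\cite{DS21}. In general $\dd_K$ can be infinite. For resistance forms it is an ordinary geodesic distance.

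\begin{corollary}\label{c:Res}
Let $(\E,\F)$ be regular and strongly local on a compact space $X$. Suppose that $\F\subset C(X)$ and $|f(x)-f(y)|^2\le R(x,y)\E(f)$ for all $f\in\F$, where $R$ is a distance inducing the topology. Let $\mu$ be a finite measure of full support dominating all energy measures.

Then there are a homeomorphism $\Phi$ of $X$ onto a set $K\subset\HH$ and a finite measure $\nu$ equivalent to $\Phi_\sharp\mu$ with the following properties. Arc length $\dd_K$ is a geodesic distance inducing the topology of $K$, and it is the intrinsic distance of the image form on $L^2(\nu)$. This form is the Cheeger energy of $\nu$ both for the norm distance and for $\dd_K$. For non-empty open $A,B$, the limit in Theorem~\ref{t:Varadhan}$(ii)$ is $\dd_K(A,B)^2$.
\end{corollary}

\paragraph{Examples}
Brownian motion on the planar Sierpi\'nski carpet~\cite{BB99} satisfies the assumptions of the corollary and has index one~\cite{Hin13b}. It is therefore a time change of the canonical diffusion on a geodesic copy of the carpet in $\R^{11}$. The same holds for the natural diffusions on post-critically finite self-similar sets with a regular harmonic structure.

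All generalized Sierpi\'nski carpets have finite index~\cite{Hin13b}, as do sub-Laplacians and closable degenerate elliptic forms with measurable coefficients. They all have Euclidean realizations. The Ornstein--Uhlenbeck form on Wiener space and the canonical form on Poisson configuration space are realized on compact subsets of $\ell^2$.

\paragraph{On the proof}
We apply Baire's theorem to pairs $(\Phi,\rho)$, where $\Phi$ is a short map for the speed measure $\rho\m$. Since $\rho$ may vary in $L^1$, errors on sets of small measure cost little. A Nash-type corrugation~\cite{Nas54} makes $\Phi$ isometric in the direction of one given function, and allows that function to be read off the image with the optimal Lipschitz constant (\S\ref{s:Cheeger}). In finite dimension there is no unused coordinate in which to store a new function. We create one by projecting five almost normal directions onto the $2$-skeleton of a fine grid, and recover the function by a majority vote (\S\ref{s:Coord}).

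The projection is that of Federer--Fleming~\cite{FF60}, and the vote recalls Kolmogorov's superposition theorem~\cite{Kol57}. Prescribing gradients off a small set goes back to Alberti~\cite{Alb91}. Category arguments for isometric maps appear in~\cite{KSS15,LeD13}. Tangential energies of measures, as in Theorem~\ref{t:Embed}$(ii)$, were studied in~\cite{BBS97}.

\paragraph{Notation}
Norms $\|\cdot\|_q$ refer to $L^q(\m)$, and $\F_b:=\F\cap L^\infty(\m)$. For $n,u\in\HH$, $n\otimes u$ is the operator $v\mapsto\la u,v\ra n$. We write $\one:=(1,\dots,1)\in\R^5$. A set is \emph{residual} if it contains a countable intersection of dense open sets.

\section{Auxiliary results}

\subsection{Dirichlet spaces}
Assumption~\eqref{eq:N} is in force until \S\ref{s:General}. By~\cite{CMR94} we may assume that the form is regular. After adding a point at infinity, which is polar because $1\in\F$, we may also assume that $X$ is compact metrizable. We use the following standard facts~\cite{BH91,FOT11}. The space $\F$ is normed by $(\E(f)+\|f\|_2^2)^{1/2}$ and is separable.

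\begin{enumerate}[label=(D\arabic*)]
\item $\Gamma$ obeys the chain rule for $C^1$ functions of finitely many elements of $\F_b$. Also, $\Gamma(f)=\Gamma(g)$ a.e.\ on $\{f=g\}$.
\item If $f_k\to f$ weakly in $L^2$, and $\Gamma(f_k)\le\rho_k$ with $\rho_k\to\rho$ in $L^1$, then $f\in\F$ and $\Gamma(f)\le\rho$.
\item If $f_k\to f\in\F$ in $L^2$ and $\limsup_k\E(f_k)\le\E(f)$, then $f_k\to f$ in $\F$ and $\Gamma(f_k)\to\Gamma(f)$ in $L^1$.
\item If $C\subset O$ with $C$ compact and $O$ open, there is $\theta\in\F\cap C(X)$ with $1_C\le\theta\le1_O$.
\end{enumerate}

\subsection{Short maps}
Let $\Cyl$ be the space of functions $\psi(\la v_1,\cdot\ra,\dots,\la v_k,\cdot\ra)$ on $\HH$, where $v_i\in\HH$ and $\psi$ is smooth with bounded derivatives of every order $\ge1$.

\begin{definition}
Let $0\le\rho\in L^1(\m)$, and let $\Phi\colon X\to\HH$ be measurable with compact essential range $K_\Phi$. We call $\Phi$ \emph{$\rho$-short} if
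\[
\la v,\Phi\ra\in\F\quad\text{and}\quad\Gamma(\la v,\Phi\ra)\le|v|^2\rho\qquad\text{for all }v\in\HH .
\]
Such a map is \emph{generating} if $\{F\circ\Phi:F\in\Cyl\}$ is dense in $\F$. It is \emph{separating} if every measurable function on $X$ is a.e.\ equal to a Borel function of $\Phi$.
\end{definition}

Generating maps are separating, since $\F$ is dense in $L^2$. A $\rho$-short map defines a field of operators $0\le\Gamma(\Phi)\le\rho$ by $\la\Gamma(\Phi)v,v'\ra=\Gamma(\la v,\Phi\ra,\la v',\Phi\ra)$, and
\begin{equation}\label{eq:chain}
\Gamma(F\circ\Phi)=\la\Gamma(\Phi)\nabla F(\Phi),\nabla F(\Phi)\ra\le|\nabla F|^2(\Phi)\,\rho,\qquad F\in\Cyl .
\end{equation}
Put $|\nabla\Phi|^2:=\tr\Gamma(\Phi)$. We say that $\Phi$ has \emph{finite energy} if $|\nabla\Phi|\in L^2$, in which case it is $|\nabla\Phi|^2$-short. If $\Phi$ is $\rho$-short and $w$ has finite energy, then
\begin{equation}\label{eq:sum}
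\Phi+w\ \text{ is }\ (\sqrt\rho+|\nabla w|)^2\text{-short}.
\end{equation}

\begin{lemma}\label{l:Lip}
Let $\Phi$ be $\rho$-short and let $F\colon K_\Phi\to\R$ be Lipschitz. Then $F\circ\Phi$ lies in the closure of $\{G\circ\Phi:G\in\Cyl\}$ in $\F$, and $\Gamma(F\circ\Phi)\le(\lip F)^2(\Phi)\,\rho$.
\end{lemma}
\begin{proof}
Extend $F$ to $\HH$ with the same Lipschitz constant $L$. Compose with finite-dimensional projections and mollify. This gives $G_k\in\Cyl$ with $|\nabla G_k|\le L$ and $G_k\to F$ uniformly on $K_\Phi$. By~\eqref{eq:chain}, $G_k\circ\Phi\to F\circ\Phi$ weakly in $\F$, which proves the first claim. By (D2), $\Gamma(F\circ\Phi)\le L^2\rho$.

For a ball $B$, apply this bound to an extension of $F|_{B\cap K_\Phi}$ with the same Lipschitz constant. By (D1), $\Gamma(F\circ\Phi)\le\Lip(F|_{B\cap K_\Phi})^2\rho$ a.e.\ on $\Phi^{-1}(B)$. Let $B$ run through a countable base.
\end{proof}

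\begin{definition}
Let $\XX$ be the set of pairs $(\Phi,\rho)$ such that $\rho\ge1$ and $\Phi$ is $\rho$-short. When $\HH=\ell^2$ we also require $\Phi$ to be continuous. The distance on $\XX$ is $\|\Phi-\Phi'\|_\infty+\|\rho-\rho'\|_1$.
\end{definition}

By (D2), $\XX$ is a complete metric space. It contains the pair $(0,1)$.

\section{Finite systems of coordinates}\label{s:Coord}
In this section $p<\infty$ and $N=p+10$. We give $\F_b^N$ the complete norm $\|\Phi\|_\infty+\||\nabla\Phi|\|_2$. A \emph{block} is a linear map $E\colon\R^N\to\R^5$ with $EE^*=I$.

\subsection{Flattening}
The next lemma moves $E\Phi$ into a $2$-dimensional polyhedron. A small translation along $\one$ can then be detected.

\begin{lemma}\label{l:Flat}
There is an absolute constant $C_0$ with the following property. Let $\Phi\in\F_b^N$, let $E$ be a block, let $\theta\in\F$ with $0\le\theta\le1$, let $W\ge1$ be bounded and measurable, and let $\delta>0$. Then there are $w\in\F_b^N$, with values in the range of $E^*$ and vanishing on $\{\theta=0\}$, and a $1$-Lipschitz function $\rr\colon\R^5\to[0,\delta/2]$, such that:
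\begin{enumerate}[$(a)$]
\item $|w|\le2\delta$, and
\[
\int W|\nabla w|^2\df\m\le C_0\int W\theta^2|\nabla(E\Phi)|^2\df\m+C_0\delta^2\int W\,\Gamma(\theta)\df\m ;
\]
\item a.e.\ on $\{\theta=1\}$, the point $E(\Phi+w)$ lies in a fixed finite union of affine $2$-planes, and
\[
\rr\big(E(\Phi+w)+t\one\big)=t\qquad\text{for all }t\in[0,\delta/2].
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Write $y\in\R^5$ as $k+u$ with $k\in\Z^5$ and $u\in[-\frac12,\frac12]^5$. Let $\lambda(y)$ be the median of $|u_1|,\dots,|u_5|$. This function is periodic and $1$-Lipschitz. If $\lambda\le s$, then three of the $|u_i|$ are at most $s$. Hence
\[
c_0:=\int_{[0,1]^5}\lambda^{-2}\df y<\infty .
\]
For $0<r\le\frac12$ define
\[
\Pi^r_i(y):=k_i+\big(-\tfrac12\big)\vee\frac{u_i}{2(\lambda(y)\vee r)}\wedge\tfrac12 .
\]
If $|u_i|=\frac12$, then $\Pi_i^r(y)=y_i$, so $\Pi^r$ is well defined and continuous. Moreover $|\Pi^r_i(y)-y_i|\le\frac12$ and $\lip\Pi_i^r\le1/(\lambda\vee r)$. Where $\lambda>0$, the value $\Pi(y):=\Pi^r(y)$ does not depend on $r$ for small $r$, and at least three of its coordinates lie in $\Z+\frac12$.

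Let $z:=E\Phi$ and $\lambda_\tau:=\lambda(z/\delta+\tau)$ for $\tau\in[0,1]^5$. By Fubini's theorem we can fix $\tau$ such that $\lambda_\tau>0$ a.e., $\lambda_\tau^{-2}|\nabla z|^2\in L^1$, and
\[
\int W\theta^2\lambda_\tau^{-2}|\nabla z|^2\df\m\le c_0\int W\theta^2|\nabla z|^2\df\m .
\]
Put $\hat z:=\delta(\Pi(z/\delta+\tau)-\tau)$. Apply Lemma~\ref{l:Lip} to $\Pi^r$ and let $r\to0$ using (D2). We get $\hat z\in\F_b^5$ and $|\nabla\hat z|^2\le5\lambda_\tau^{-2}|\nabla z|^2$. Set $w:=\theta E^*(\hat z-z)$. Then $(a)$ follows from the Leibniz rule.

On $\{\theta=1\}$ we have $E(\Phi+w)=\hat z$. This vector is bounded, and $\hat z_i\in\Lambda_i:=\delta(\Z+\frac12-\tau_i)$ for at least three indices $i$. Let $\rr(y)$ be the median of the five numbers $\dist(y_i,\Lambda_i)$. For $y=\hat z+t\one$, at least three of them equal $t$, and so does their median.
\end{proof}

\subsection{Generating maps}

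\begin{proposition}\label{p:Gen}
Generating maps are residual in $\F_b^N$.
\end{proposition}
\begin{proof}
Let $\Phi\in\F_b^N$ and $\eta>0$. The submatrix of $\Gamma(\Phi)$ formed by the first $p+5$ coordinates has rank at most $p$. So at a.e.\ point there is a block $E$, involving only these coordinates, with $\Gamma(\Phi)E^*=0$. The set of blocks is compact. Hence there are a Borel partition $X_1,\dots,X_J$ of $X$ and blocks $E_1,\dots,E_J$, involving only the first $p+5$ coordinates, such that
\begin{equation}\label{eq:normal}
|\nabla(E_j\Phi)|^2\le\eta|\nabla\Phi|^2\quad\text{a.e.\ on }X_j .
\end{equation}
Fix $f\in\F$ with $0\le f\le1$, and $\eps>0$. Countably many such $f$ span a dense subspace of $\F$.

\paragraph{Step 1: separating maps are residual}
The set of $\Phi$ such that $\|F\circ\Phi-f\|_1<\eps$ for some $F\in C_b(\R^N)$ is open. It suffices to show that it is dense.

Choose compact sets $C_j\subset X_j$ with $\m(X\setminus\bigcup_jC_j)<\eps/2$. By (D4), choose cut-offs $\theta_j$ with disjoint supports, equal to $1$ on $C_j$, and with $\sum_j\int_{X\setminus C_j}\theta_j^2|\nabla\Phi|^2\df\m<\eta$. Let $w_j$ be given by Lemma~\ref{l:Flat} for $E_j$, $\theta_j$ and $W=1$. By~\eqref{eq:normal}, the map $\Phi_1:=\Phi+\sum_jw_j$ is within $O(\sqrt\eta)$ of $\Phi$ when $\delta$ is small. On $\bigcup_jC_j$ it takes values a.e.\ in a finite union $Z$ of hyperplanes.

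Choose $v\in\R^N$ transversal to all these hyperplanes, and put $T(y):=\inf\{s\ge0:y-sv\in Z\}$. A line with direction $v$ meets $Z$ in a finite set. So for each $y\in Z$ we have $T(y+sv)=s$ for all sufficiently small $s\ge0$. Thus $\Phi_2:=\Phi_1+tfv$ satisfies
\[
\big\|(1\wedge T/t)\circ\Phi_2-f\big\|_1<\eps
\]
for all small $t>0$. Finally, approximate $1\wedge T/t$ in $L^1((\Phi_2)_\sharp\m)$ by a bounded continuous function.

\paragraph{Step 2: generating maps are residual}
The set of $\Phi$ such that $\|F\circ\Phi-f\|_\F<\eps$ for some $F\in\Cyl$ is open, by the chain rule. To show that it is dense, it suffices by Step~1 and Lemma~\ref{l:Lip} to prove the following. Arbitrarily close to each separating $\Phi$ there is $\Phi'$ such that $f$ is a Lipschitz function of $\Phi'$.

Since $\Phi$ is separating, $X_j=\Phi^{-1}(Y_j)$ up to null sets, with disjoint Borel sets $Y_j\subset\R^N$. Choose compact sets $C_j\subset Y_j$ whose union $C$ satisfies $\int_{\{\Phi\notin C\}}|\nabla\Phi|^2\df\m<\eta$. Choose $r>0$ such that the closed $5r$-neighborhoods of the $C_j$ are disjoint. Put $d_j:=\dist(\cdot,C_j)$ and $d:=\min_jd_j$. Take Lipschitz functions $\theta_0,\dots,\theta_J$ of $\Phi$, with values in $[0,1]$, such that
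\begin{align*}
&\theta_j=1\text{ where }d_j(\Phi)\le4r,&&\theta_j=0\text{ where }d_j(\Phi)\ge5r\qquad(j\ge1),\\
&\theta_0=1\text{ where }d(\Phi)\ge r,&&\theta_0=0\text{ where }\Phi\in C .
\end{align*}
Let $E_0$ be the projection onto the last five coordinates, so that $E_0E_j^*=0$ for $j\ge1$. For $j=0,\dots,J$, let $w_j$ and $\rr_j$ be given by Lemma~\ref{l:Flat} for $E_j$, $\theta_j$ and $W=1$. For $0<t\le\delta/2$ set
\[
\Phi':=\Phi+\sum_{j=0}^J\big(w_j+tf\theta_jE_j^*\one\big).
\]
By~\eqref{eq:normal} and the choice of $C$, the sum $\sum_{j=0}^J\int\theta_j^2|\nabla(E_j\Phi)|^2\df\m$ is $O(\eta)$. At each point at most two of the $\theta_j$ are non-zero. So for small $\delta$ the map $\Phi'$ is within $O(\sqrt\eta)$ of $\Phi$, and $\|\Phi'-\Phi\|_\infty\le r$.

On $\{\theta_j=1\}$, every summand other than the $j$-th is either zero or annihilated by $E_j$. Hence Lemma~\ref{l:Flat}$(b)$ gives
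\[
\rr_j(E_j\Phi')=tf\quad\text{a.e.\ on }\{\theta_j=1\}.
\]
For $j\ge1$, let $\chi_j$ be Lipschitz on $\R^N$, equal to $1$ on $\{d_j\le2r\}$ and to $0$ on $\{d_j\ge3r\}$. Let $\chi_0:=1-\sum_{j\ge1}\chi_j$. For every $j\ge0$, the condition $\chi_j(\Phi')\ne0$ implies $\theta_j=1$. Therefore
\[
f=t^{-1}\sum_{j=0}^J\chi_j(\Phi')\,\rr_j(E_j\Phi')\quad\text{a.e.}\qedhere
\]
\end{proof}

\section{Cheeger energies}\label{s:Cheeger}
From now on $\HH$ is either $\ell^2$ or $\R^{p+10}$.

\subsection{Corrugation}
In~\eqref{eq:chain} the inequality is usually strict. We now modify $\Phi$ and $F$ so that it almost becomes an equality.

\begin{proposition}\label{p:Corr}
Let $(\Phi,\rho)\in\XX$. Assume that $\Phi$ is separating and of finite energy, and that $\dim\ker\Gamma(\Phi)\ge2$ a.e. Let $F_0\in\Cyl$ and $\eps>0$. Then there are $(\Phi',\rho')\in\XX$ within distance $\eps$ of $(\Phi,\rho)$, and $F\in\Cyl$, such that
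\[
\|F\circ\Phi'-F_0\circ\Phi\|_\infty<\eps,\qquad\int|\nabla F|^2(\Phi')\,\rho'\df\m<\E(F_0\circ\Phi)+\eps .
\]
\end{proposition}
\begin{proof}
Let $\nu:=\Phi_\sharp(\rho\m)$, and let $L\ge1$ bound $|\nabla F_0|$. Since $\Phi$ is separating, $\Gamma(\Phi)/\rho=A(\Phi)$ for a Borel map $A$ into the separable space of trace-class operators. We have $0\le A\le I$ and $\E(F_0\circ\Phi)=\int\la A\nabla F_0,\nabla F_0\ra\df\nu$. We will choose $\eta$, then $\kappa$, then $\delta$, all in $(0,1)$.

\paragraph{Step 1: linear algebra}
Fix an operator $0\le A\le I$, a vector $a$ with $|a|\le L$, and a unit vector $n\in\ker A$ orthogonal to $a$. Put
\[
u:=a-Aa,\qquad c:=\big(\la Aa,u\ra+\eta\big)^{1/2}.
\]
Then $n\perp u$, $|u|\le L$ and $\sqrt\eta\le c\le2L$. Since $a-u=Aa\perp n$,
\begin{equation}\label{eq:alg1}
|a-u\pm cn|^2=\la Aa,a\ra+\eta .
\end{equation}
The Cauchy--Schwarz inequality for the form $I-A$ gives
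\[
\la u,A^{1/2}v\ra^2=\la(I-A)A^{1/2}a,v\ra^2\le c^2\la(I-A)v,v\ra\qquad(v\in\HH).
\]
As $n$ is orthogonal to the range of $A^{1/2}$, it follows that
\begin{equation}\label{eq:alg2}
\|(I+b\,n\otimes u)A^{1/2}\|\le1\qquad\text{whenever }|b|\le1/c .
\end{equation}

\paragraph{Step 2: construction}
Choose smooth functions $h,s,\beta$ on $\R$, depending only on $\eta$, as follows.
\begin{itemize}
\item $h$ is $1$-periodic, $|h|,|h'|\le1$, and $|h'|=1$ outside a set of measure $\eta$ in each period.
\item $s(t)-t$ is $1$-periodic and bounded by $1$, and $s(t)\in\Z$ outside a set of measure $\eta$ in each period.
\item $\beta(t)=\sin(2\pi kt)/(2\pi k)$, with $k\in\mathbb N$ so large that $\|\beta\|_\infty\|h''\|_\infty\le1$.
\end{itemize}
Choose finitely many disjoint compact sets $C_j\subset\HH$ with $\nu(\HH\setminus\bigcup_jC_j)<\kappa$. We may arrange that on each $C_j$ both $A$ and $\nabla F_0$ have oscillation less than $\kappa$, and $\dim\ker A\ge2$. Let $A_j$ and $a_j$ be their values at some point of $C_j$. Choose a unit vector $n_j\in\ker A_j$ orthogonal to $a_j$, and define $u_j,c_j$ as in Step~1.

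Take $\theta_j\in\Cyl$ with values in $[0,1]$ and disjoint supports, such that $\theta_j=1$ on a neighborhood of $C_j$. This is possible because some finite-dimensional projections of the $C_j$ are disjoint. For $\tau,\tau'\in[0,1]$ put
\[
t_j(y):=\la u_j,y\ra/\delta+\tau,\qquad z_j(y):=\la n_j,y\ra/\delta+\tau' .
\]
By Fubini's theorem we can choose $\tau,\tau'$, depending on $\delta$, so that the set
\[
G:=\bigcup_j\{y\in C_j:\ |h'(t_j(y))|=1,\ s(z_j(y))\in\Z\}
\]
satisfies $\nu(\HH\setminus G)\le\kappa+2\eta\,\nu\HH$. Define
\begin{align*}
\Psi(y)&:=y+\delta\sum_j\theta_j\big[s(z_j)-z_j+h(t_j)/c_j\big]n_j ,\\
F(y)&:=F_0(y)+\delta\sum_j\theta_j\,c_j\,h'(t_j)\,\beta\big(z_j-h(t_j)/c_j\big),
\end{align*}
and
\[
\Phi':=\Psi\circ\Phi,\qquad\rho':=\rho\cdot\big(1\vee\|D\Psi\,A^{1/2}\|^2\big)\circ\Phi .
\]
Then $F\in\Cyl$, and $(\Phi',\rho')\in\XX$ by the chain rule. Both $\|\Phi'-\Phi\|_\infty$ and $\|F\circ\Phi'-F_0\circ\Phi\|_\infty$ tend to $0$ with $\delta$.

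\paragraph{Step 3: the new density}
We have
\[
D\Psi=I+\sum_j\theta_j\,n_j\otimes\big[(s'(z_j)-1)n_j+h'(t_j)u_j/c_j\big]+O(\delta),
\]
where the error term vanishes near each $C_j$. So for small $\delta$ we have $\|D\Psi\|\le B$, with $B\ge1$ depending only on $\eta$ and $L$.

On $C_j$, the relation $A_jn_j=0$ and~\eqref{eq:alg2} give $\|D\Psi\,A_j^{1/2}\|\le1$. Hence $\|D\Psi\,A\,D\Psi^*\|\le1+B^2\kappa$ there. Consequently
\begin{equation}\label{eq:rho}
\|\rho'-\rho\|_1\le B^2\kappa\,(\nu\HH+1).
\end{equation}

\paragraph{Step 4: the new gradient}
Write $\omega_j:=z_j-h(t_j)/c_j$. Then
\[
\nabla F=\nabla F_0+\sum_j\theta_j\Big[c_jh''(t_j)\beta(\omega_j)u_j+h'(t_j)\beta'(\omega_j)\big(c_jn_j-h'(t_j)u_j\big)\Big]+O(\delta),
\]
and again the error term vanishes near each $C_j$. Thus $|\nabla F|\le7L^2$ for small $\delta$. Note that this bound does not depend on $\eta$.

Let $y\in G\cap C_j$. Since $n_j\perp u_j$, we have $t_j(\Psi y)=t_j(y)$ and $\omega_j(\Psi y)=s(z_j(y))\in\Z$. At integers $\beta=0$ and $\beta'=1$. Therefore, for small $\delta$,
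\[
\nabla F(\Psi y)=\nabla F_0(\Psi y)-u_j\pm c_jn_j,\qquad|\nabla F_0(\Psi y)-a_j|\le2\kappa .
\]
By~\eqref{eq:alg1}, $|\nabla F|^2\circ\Psi\le\la A\nabla F_0,\nabla F_0\ra+\eta+C\kappa$ on $G$. Here and below $C$ depends only on $L$ and $\nu\HH$. Using the bound $7L^2$ off $G$, we obtain
\[
\int|\nabla F|^2(\Phi')\,\rho'\df\m\le\E(F_0\circ\Phi)+C(\eta+\kappa)+C\|\rho'-\rho\|_1 .
\]
In view of~\eqref{eq:rho}, it remains to take $\eta$ small, then $\kappa$ small, then $\delta$ small.
\end{proof}

\subsection{Generic pairs}

\begin{theorem}\label{t:Generic}
The pairs $(\Phi,\rho)$ with the following property are residual in $\XX$: for every $f\in\F$ there are $F_k\in\Cyl$ such that
\begin{equation}\label{eq:R}\tag{R}
F_k\circ\Phi\to f\ \text{ in }\F,\qquad|\nabla F_k|^2(\Phi)\,\rho\to\Gamma(f)\ \text{ in }L^1(\m).
\end{equation}
If $\HH=\ell^2$, the pairs with $\Phi$ injective are residual as well.
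\end{theorem}
\begin{proof}
First we show that the pairs which satisfy the assumptions of Proposition~\ref{p:Corr}, and have $\Phi$ generating, are dense. For $\HH=\R^{p+10}$ this follows from Proposition~\ref{p:Gen} and~\eqref{eq:sum}.

For $\HH=\ell^2$, let $(f_j)_{j\ge1}\subset\F\cap C(X)$ be dense in $\F$ and in $C(X)$. Let $P_k$ be the projection onto the first $k$ coordinates. Then $P_k\Phi$ is $\rho$-short, and $P_k\Phi\to\Phi$ uniformly. If the constants $b_j>0$ are small enough, the map
\[
P_k\Phi+\sum_{j\ge1}b_jf_j\,e_{k+2+j}
\]
is continuous, injective, generating and of finite energy, and it has two vanishing coordinates. Apply~\eqref{eq:sum}. This also proves the last assertion of the theorem, since it is an open condition that $\Phi(x)\ne\Phi(x')$ for all $x,x'$ at distance at least $1/i$.

For $f\in\F$ and $\eps>0$, let $\mathfrak U_{f,\eps}$ be the set of pairs for which some $F\in\Cyl$ satisfies
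\[
\|F\circ\Phi-f\|_2<\eps,\qquad\int|\nabla F|^2(\Phi)\,\rho\df\m<\E(f)+\eps .
\]
This set is open. It is dense by the preceding paragraphs and Proposition~\ref{p:Corr}, applied with $F_0\circ\Phi$ close to $f$ in $\F$.

Let $(\Phi,\rho)$ lie in $\mathfrak U_{f,1/i}$ for all $i$ and all $f$ in a countable dense subset of $\F$. Then it lies in every $\mathfrak U_{f,\eps}$. So for each $f\in\F$ there are $F_k$ with $F_k\circ\Phi\to f$ in $L^2$ and $\limsup_k\int|\nabla F_k|^2(\Phi)\rho\df\m\le\E(f)$. By~\eqref{eq:chain} and (D3), $F_k\circ\Phi\to f$ in $\F$. The non-negative function $|\nabla F_k|^2(\Phi)\rho-\Gamma(F_k\circ\Phi)$ then has integral tending to zero, which gives~\eqref{eq:R}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Embed}]
Take a pair as in Theorem~\ref{t:Generic} within distance $\eps$ of $(0,1)$. If $\HH=\ell^2$, take $\Phi$ injective, which gives $(iii)$. We have $K=K_\Phi$.

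$(i)$ Since $\Phi$ is generating, $U\colon F\mapsto F\circ\Phi$ is unitary from $L^2(\nu)$ onto $L^2(\rho\m)$. Extend $\E$ by $+\infty$ outside $\F$. By Lemma~\ref{l:Lip} and lower semicontinuity, $\E(UF)\le\Ch_{K,\nu}(F)$.

Conversely, let $f\in\F_b$, and take $F_k$ as in~\eqref{eq:R}. Truncate $F_k$ at $\pm\|f\|_\infty$. This does not increase $\lip F_k$, and the truncated functions converge to $U^{-1}f$ in $L^2(\nu)$. So $\Ch_{K,\nu}(U^{-1}f)\le\E(f)$. Unbounded $f$ are handled by truncating $f$. Thus $U$ identifies the two forms.

Take $\Phi$ quasi-continuous. Countably many functions in $\F\cap C(X)$ separate the points of $X$. By~\eqref{eq:R}, each of them is a quasi-everywhere limit of functions of $\Phi$. So $\Phi$ is injective outside a polar set, and there is a nest of compact sets on each of which $\Phi$ is a homeomorphism. Their images form a nest for $\Ch_{K,\nu}$, because $U$ identifies the forms.

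$(ii)$ Let $A:=\Gamma(\Phi)/\rho$, which is a measurable function of $\Phi$. By $(i)$ and~\eqref{eq:chain}, it suffices to show that $A=A^2$. Fix $v\in\HH$, apply~\eqref{eq:R} to $f=\la v,\Phi\ra$, and put $b_k:=\nabla F_k(\Phi)$. Then $A^{1/2}(v-b_k)\to0$ and $(I-A)^{1/2}b_k\to0$ in $L^2(\rho\m)$. Since
\[
|(A-A^2)^{1/2}v|\le|A^{1/2}(v-b_k)|+|(I-A)^{1/2}b_k| ,
\]
we conclude that $(A-A^2)v=0$ a.e. Let $v$ run through a basis.
\end{proof}

\begin{remark}[Necessity of the time change]\label{r:Sturm}
Sturm~\cite{Stu97} gives a uniformly elliptic form $\E$ on $L^2(\R^2)$ which is smaller than the Dirichlet integral, is different from it, and has the Euclidean intrinsic distance. Suppose that $\E$ were the Cheeger energy of Lebesgue measure for a distance $\dd$ inducing the topology. Then $\dd$ would be at most the intrinsic distance, hence at most the Euclidean one. So $\E$ would dominate the Dirichlet integral, a contradiction.
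\end{remark}

\section{Varadhan short-time asymptotics}

\subsection{The Sobolev-to-Lipschitz property}
Let $\mathcal A(\Phi)$ be the set of Lipschitz functions $F$ on $\HH$ with $\lip F<1$ at every point of $K_\Phi$. Here $\lip F$ is computed in $\HH$. The next lemma upgrades the integral bound in~\eqref{eq:R} to a pointwise one.

\begin{lemma}\label{l:Point}
Let $(\Phi,\rho)\in\XX$ have property~\eqref{eq:R}. Let $f\in\F$ with $\Gamma(f)\le\rho$, and let $\eta>0$. Arbitrarily close to $(\Phi,\rho)$ there is a pair $(\Phi',\rho')\in\XX$ for which some Lipschitz $F'\colon\HH\to\R$ satisfies
\[
\lip F'<1+5\eta\ \text{ on }K_{\Phi'},\qquad\|F'\circ\Phi'-f\|_2<\eta .
\]
\end{lemma}
\begin{proof}
Let $\kappa>0$. For large $k$, the function $F:=F_k$ of~\eqref{eq:R} and $q:=|\nabla F|$ satisfy
\begin{equation}\label{eq:bad}
\|F\circ\Phi-f\|_2<\eta/2,\qquad\int_{\{q(\Phi)>1+\eta\}}q(\Phi)^2\rho\df\m<\kappa .
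\end{equation}
Indeed, on the domain of integration, $q(\Phi)^2\rho$ is at most a constant, depending only on $\eta$, times $q(\Phi)^2\rho-\Gamma(f)$. The function $q$ is bounded and Lipschitz.

Let $\theta$ be a Lipschitz function of $q(\Phi)$ with values in $[0,1]$, equal to $0$ where $q(\Phi)\le1+\eta$ and to $1$ where $q(\Phi)\ge1+2\eta$. Below, $C$ denotes absolute constants, and $o(1)$ and $O(\delta)$ refer to $\delta\to0$ with $F$ fixed.

\paragraph{Step 1: making room}
For each $\delta>0$ there are $(\Phi_1,\rho_1)\in\XX$, vectors $v_1,v_2$ of norm at most $3$, and a $1$-Lipschitz map $\rr\colon\HH\to[0,\delta/2]^2$, with the following properties. First,
\begin{equation}\label{eq:room1}
\|\Phi_1-\Phi\|_\infty\le4\delta,\qquad\int\big(1+q(\Phi)^2\big)\big(\sqrt{\rho_1}-\sqrt\rho\big)^2\df\m\le C\kappa+o(1).
\end{equation}
Second, a.e.\ on $\{\theta=1\}$,
\begin{equation}\label{eq:room2}
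\rr(\Phi_1+t_1v_1+t_2v_2)=(t_1,t_2)\qquad\text{for all }t_1,t_2\in[0,\delta/2].
\end{equation}

If $\HH=\ell^2$, obtain $\Phi_1$ by setting two sufficiently late coordinates of $\Phi$ equal to zero. Let $\rho_1=\rho$, let $v_1,v_2$ be the corresponding basis vectors, and let $\rr$ consist of these two coordinates truncated to $[0,\delta/2]$.

If $\HH=\R^{p+10}$, let $E_1,E_2$ be the projections onto two disjoint sets of five coordinates. Lemma~\ref{l:Flat}, with $\theta$ and $W=1+q(\Phi)^2$, gives $w_i$ and $\rr_i$ for $i=1,2$. Put
\[
\Phi_1:=\Phi+w_1+w_2,\qquad\sqrt{\rho_1}:=\sqrt\rho+|\nabla(w_1+w_2)|,
\]
and let $v_i:=E_i^*\one$ and $\rr:=(\rr_1\circ E_1,\rr_2\circ E_2)$. Then~\eqref{eq:room1} follows from~\eqref{eq:bad} and $|\nabla(E_i\Phi)|^2\le5\rho$.

\paragraph{Step 2: adding a spiral}
Identify $\R^2$ with $\mathbb C$. Put $f_1:=F\circ\Phi_1$, $\lambda:=4/\delta$, and
\[
\zeta=\zeta_1+\mathrm i\zeta_2:=\frac{1+\mathrm i+e^{\mathrm i\lambda f_1}}{\lambda}\in[0,\delta/2]^2,\qquad\Phi':=\Phi_1+\theta(\zeta_1v_1+\zeta_2v_2).
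\]
Let $\sqrt{\rho'}:=\sqrt{\rho_1}+|\nabla(\Phi'-\Phi_1)|$, so that $(\Phi',\rho')\in\XX$. We have
\[
|\nabla(\Phi'-\Phi_1)|^2\le C\theta^2q(\Phi_1)^2\rho_1+C\delta^2\Gamma(\theta).
\]
By~\eqref{eq:bad} and~\eqref{eq:room1}, the right-hand side has integral at most $C\kappa+o(1)$. Hence $(\Phi',\rho')$ is as close as we wish to $(\Phi,\rho)$, if first $\kappa$ and then $\delta$ are small.

\paragraph{Step 3: reading the function off the spiral}
Write $\rr=(r_1,r_2)$, and define
\[
\tilde F(y):=F\big(y-r_1(y)v_1-r_2(y)v_2\big),\qquad S(s,\xi):=s+\operatorname{Im}\Big[\Big(\xi-\frac{1+\mathrm i}\lambda\Big)e^{-\mathrm i\lambda s}\Big].
\]
The function $F^\sharp:=S(\tilde F,\rr)$ is Lipschitz, and $\sup|F^\sharp-F|=O(\delta)$. By~\eqref{eq:room2}, a.e.\ on $\{\theta=1\}$ we have $\rr(\Phi')=\zeta$ and $\tilde F(\Phi')=f_1$. So the point $y=\Phi'(x)$ satisfies
\begin{equation}\label{eq:spiral}
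\rr(y)=\big(1+\mathrm i+e^{\mathrm i\lambda\tilde F(y)}\big)/\lambda
\end{equation}
for a.e.\ $x\in\{\theta=1\}$. This condition on $y$ is closed. For small $\delta$ it therefore holds at every $y\in K_{\Phi'}$ with $q(y)\ge1+3\eta$.

Where~\eqref{eq:spiral} holds, $\partial_sS=0$ and $|\nabla_\xi S|=1$ at the point $(\tilde F(y),\rr(y))$. Since $\rr$ is $1$-Lipschitz, $\lip F^\sharp(y)\le1$.

Let $\chi$ be a Lipschitz function of $q$ with values in $[0,1]$, equal to $0$ where $q\le1+3\eta$ and to $1$ where $q\ge1+4\eta$. Put $F':=(1-\chi)F+\chi F^\sharp$. On $K_{\Phi'}$,
\[
\lip F'\le(1-\chi)q+\chi\lip F^\sharp+\Lip(\chi)|F^\sharp-F|\le1+4\eta+O(\delta).
\]
Also $\|F'\circ\Phi'-F\circ\Phi\|_\infty=O(\delta)$. Taking $\delta$ small completes the proof.
\end{proof}

\begin{proposition}\label{p:SL}
The pairs $(\Phi,\rho)$ with the following property are residual in $\XX$: every $f\in\F$ with $\Gamma(f)\le\rho$ is an $L^2(\m)$-limit of functions $F_k\circ\Phi$ with $F_k\in\mathcal A(\Phi)$.
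\end{proposition}
\begin{proof}
For $g\in L^2(\m)$ put
\[
\omega_g(\rho):=\inf\{\|g-f\|_2:f\in\F,\ \Gamma(f)\le\rho\},\qquad\omega'_g(\Phi):=\inf\{\|g-F\circ\Phi\|_2:F\in\mathcal A(\Phi)\}.
\]
By Lemma~\ref{l:Lip}, $\omega_g\le\omega_g'$ on $\XX$. By (D2) and weak compactness, $\omega_g$ is lower semicontinuous. If $F\in\mathcal A(\Phi)$, then $\{\lip F<1\}$ is an open neighborhood of the compact set $K_\Phi$. So $F\in\mathcal A(\Phi')$ for all $\Phi'$ uniformly close to $\Phi$, and $\omega'_g$ is upper semicontinuous. Hence $\{\omega'_g-\omega_g<3\eps\}$ is open for every $\eps>0$.

This set is also dense. Let $(\Phi,\rho)$ have property~\eqref{eq:R}, and choose $f$ with $\Gamma(f)\le\rho$ and $\|g-f\|_2<\omega_g(\rho)+\eps$. Apply Lemma~\ref{l:Point} with $\eta$ small. Then $F'/(1+5\eta)\in\mathcal A(\Phi')$, so $\omega'_g(\Phi')<\omega_g(\rho)+2\eps$. By lower semicontinuity, $\omega_g(\rho')>\omega_g(\rho)-\eps$ if the new pair is close enough to the old one.

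Thus, on a residual set, $\omega_g=\omega'_g$ for all $g$ in a countable dense subset of $L^2(\m)$. Both sides are $1$-Lipschitz in $g$, so equality holds for all $g$. Take $g=f$.
\end{proof}

\subsection{The Rademacher property and Varadhan's formula}
We use the following theorem of Hino and Ram\'irez~\cite{HR03}, in our normalization. For a strongly local form satisfying~\eqref{eq:N}, and sets $A,B$ of positive measure,
\begin{equation}\label{eq:HR}
\lim_{t\to0}\Big(-4t\log\int_AT_t1_B\df\m\Big)=\bar\dd(A,B)^2,\qquad\bar\dd(A,B):=\sup_{\substack{f\in\F_b\\ \Gamma(f)\le1}}\Big(\essinf_Bf-\esssup_Af\Big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:Varadhan}]
In the proof of Theorem~\ref{t:Embed}, choose the pair also in the residual set of Proposition~\ref{p:SL}. Let $\mathbb L$ be the set of bounded functions $f$ on $K$ with $f\circ\Phi\in\F$ and $\Gamma(f\circ\Phi)\le\rho$. These are the bounded functions whose carr\'e du champ for $\Ch_{K,\nu}$ is at most $1$. By (D1) and (D2), $\mathbb L$ is closed under finite minima and under bounded a.e.\ limits.

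$(i)$ Let $f\in\mathbb L$. By Proposition~\ref{p:SL}, $f$ is the a.e.\ limit of a sequence $F_k\in\mathcal A(\Phi)$. Each $F_k$ is $1$-Lipschitz for $\dd_K$. Truncating $\limsup_kF_k$ at $\pm\|f\|_\infty$ gives the required version of $f$.

For the converse, let $C\subset K$ be compact and $M>0$. Let $\dd^r(y,C)$ be the infimum of the lengths of finite chains in $K$ from $y$ to $C$ with steps at most $r$. The function $\dd^r(\cdot,C)\wedge M$ is Lipschitz on $K$, with $\lip\le1$. So it lies in $\mathbb L$ by Lemma~\ref{l:Lip}. As $r\downarrow0$ it increases to $\dd_K(\cdot,C)\wedge M$, by the Arzel\`a--Ascoli theorem. Hence $\dd_K(\cdot,C)\wedge M\in\mathbb L$.

Now let $f$ be bounded, measurable and $1$-Lipschitz for $\dd_K$, and let $\eps>0$. Choose countably many compact sets $C_j$ covering almost all of $K$, on each of which $f$ has oscillation at most $\eps$. With $M>2\sup|f|$, the function
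\[
f_\eps:=\inf_j\Big(\sup_{C_j}f+\dd_K(\cdot,C_j)\wedge M\Big)
\]
lies in $\mathbb L$, and $f\le f_\eps\le f+\eps$ a.e. Hence $f\in\mathbb L$.

$(ii)$ We argue as in~\cite[\S4]{DS21}, applying~\eqref{eq:HR} to $\Ch_{K,\nu}$. Given $A'$ and $B'$, choose a $\sigma$-compact set $A''\subset A'$ of full measure. Then $\dd_K(\cdot,A'')\wedge M\in\mathbb L$ for every $M$, and so $\bar\dd(A,B)\ge\dd_K(A',B')$.

Conversely, take Borel $\dd_K$-Lipschitz versions of a maximizing sequence $f_k$ in~\eqref{eq:HR}. Let $A'$ be the set of points of $A$ where $f_k\le\esssup_Af_k$ for all $k$. Let $B'$ be the set of points of $B$ where $f_k\ge\essinf_Bf_k$ for all $k$. These sets have full measure, and $\dd_K(A',B')\ge\bar\dd(A,B)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:Res}]
By the resistance inequality, $(\E,\F)$ is a regular Dirichlet form on $L^2(\mu)$ satisfying~\eqref{eq:N}, and convergence in $\F$ implies uniform convergence. Apply Theorems~\ref{t:Embed} and~\ref{t:Varadhan}. The map $\Phi$ is continuous and generating, hence injective, hence a homeomorphism onto $K$.

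The functions $\dd^r(\cdot,\Phi y)\wedge M$ are continuous and have energy at most $\nu K$. Letting $r\to0$ and $M\to\infty$ gives
\[
|\Phi x-\Phi y|^2\le\dd_K(\Phi x,\Phi y)^2\le\nu K\cdot R(x,y).
\]
So $\dd_K$ is finite and induces the topology. It is geodesic by compactness.

By Theorem~\ref{t:Varadhan}$(i)$ and continuity, $\mathbb L$ is exactly the set of $1$-Lipschitz functions for $\dd_K$. Thus $\dd_K$ is the intrinsic distance. Localizing as in Lemma~\ref{l:Lip} shows that the Cheeger energy for $\dd_K$ is at least the given form. It is at most $\Ch_{K,\nu}$, because $\dd_K$ dominates the norm distance. Finally, subsets of full measure of an open set are dense in it, which gives the last assertion.
\end{proof}

\section{General Dirichlet spaces}\label{s:General}
We now drop~\eqref{eq:N}. The \emph{time change} by a smooth measure $\mu$ of full quasi-support is the form $(\E,\F_e\cap L^2(\mu))$ on $L^2(\mu)$, where $\F_e$ is the extended domain. It has the same nests and the same energy measures as $(\E,\F)$. If the form is regular and $\mu$ is Radon, the time change is regular with the same special standard cores; see~\cite[\S5.2]{CF12} and~\cite[\S6.2]{FOT11}. In particular, time changes preserve the index.

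\begin{proof}[Proof of Theorem~\ref{t:General}]
By~\cite{CMR94} we may assume that the form is regular. Let $\mu$ be the sum of a finite measure equivalent to $\m$ and of a convergent series of positive multiples of the energy measures of a dense sequence in $\F$. Then $\mu$ is finite and smooth, has full quasi-support, and dominates all energy measures~\cite{Hin10}. After the time change by $\mu$, we may therefore assume that $\m X<\infty$ and that there is a carr\'e du champ. In this situation $1\in\F$ if and only if the form is recurrent.

If $X$ is compact, then $1\in\F$ and Theorem~\ref{t:Embed} applies. It also gives the Euclidean assertion whenever $1\in\F$. In the remaining cases we compactify and then invert.

\paragraph{Step 1: compactification}
Let $X^*=X\cup\{\partial\}$ be the one-point compactification, with $\m\{\partial\}=0$. Put $\F^*:=\F+\R$ and $\Gamma(f+c):=\Gamma(f)$. This is a regular strongly local Dirichlet form on $X^*$. It satisfies~\eqref{eq:N}, has index $p$, and its part on $X$ is $(\E,\F)$. Apply Theorem~\ref{t:Embed} to it.

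In the cases left to consider, either $\Phi$ is a homeomorphism of $X^*$, or $1\notin\F$ and then $\partial$ is not polar. Either way, $o:=\Phi(\partial)\in K$ is well defined. The map $\Phi$ identifies the time change of $(\E,\F)$ by $\rho\m$ with the part of $\Ch_{K,\nu}$ on $K\setminus\{o\}$. The Lipschitz functions on $K$ that vanish near $o$ form a special standard core $\mathcal L$ of this part~\cite[\S4.4]{FOT11}.

\paragraph{Step 2: inversion}
Put
\[
\iota(y):=\frac{y-o}{|y-o|^2},\qquad Y:=\iota(K\setminus\{o\}),\qquad\hat\nu:=\iota_\sharp\big(|y-o|^{-4}\nu\big).
\]
Then $Y$ is proper and $\hat\nu$ is Radon. The map $F\mapsto F\circ\iota$ sends the Lipschitz functions on $Y$ with bounded support onto $\mathcal L$. Since $|\iota y-\iota y'|=|y-y'|/(|y-o|\,|y'-o|)$, it preserves the integral of $(\lip F)^2$.

For such $F$ we have $\Ch_{Y,\hat\nu}(F)=\Ch_{K,\nu}(F\circ\iota)$. Indeed, an approximating sequence on either side can be multiplied, at no asymptotic cost, by a Lipschitz cut-off that equals $1$ near the support of the limit. On the support of the cut-off, the measures $\nu$ and $|y-o|^{-4}\nu$ are comparable.

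By its definition, $\Ch_{Y,\hat\nu}$ is the lower semicontinuous envelope of its restriction to these functions. It therefore corresponds under $\iota$ to the closure of $\Ch_{K,\nu}|_{\mathcal L}$ in $L^2(|y-o|^{-4}\nu)$. That closure is the time change of the part form by $|y-o|^{-4}\nu$. So $\iota\circ\Phi$ is the required map.

\paragraph{Step 3: the lower bound on the dimension}
Suppose that a time change is quasi-homeomorphic to the Cheeger energy of a measure on $\R^N$. By mollification, as in Lemma~\ref{l:Lip}, smooth compactly supported functions are dense in its domain. By the chain rule, their energy matrices have rank at most $N$, and this bound passes to limits. Hence $p\le N$.
\end{proof}

\begin{remark}[Limits of the results]
The constant $10$ is not optimized. It cannot be lowered below $2$: Brownian motion on a non-planar metric graph has index one and no non-empty polar sets, so it has no realization in $\R^2$.

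The pair $(\Phi,\rho)$ is obtained from Baire's theorem and is not canonical. Theorem~\ref{t:Varadhan} concerns the time-changed diffusion, not the original one. No volume doubling or Poincar\'e inequality is asserted. On the Vicsek set, for instance, no time change has two-sided Gaussian heat kernel bounds for a distance quasisymmetric to the Euclidean one~\cite{KM23}.
\end{remark}

\bigskip
\begin{center}
\begin{tabular}{cl}
&\textbf{List of notations}\\
$\HH$&$\ell^2$, or $\R^{p+10}$ when the index $p$ is finite\\
$\Cyl$&smooth cylinder functions on $\HH$\\
$\lip F$&asymptotic Lipschitz constant\\
$\Ch_{Y,\nu}$&Cheeger energy\\
$K_\Phi$&essential range of $\Phi$\\
$\Gamma(\Phi)$, $|\nabla\Phi|^2$&energy matrix of $\Phi$, and its trace\\
$\XX$&space of pairs $(\Phi,\rho)$ with $\Phi$ $\rho$-short\\
$\dd_K$&arc length distance in $K$
\end{tabular}
\end{center}

\end{document}
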